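\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\emb}{\operatorname{emb}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\dtv}{d_{\mathrm{TV}}}

\title{An expectation threshold theorem for\\ random regular graphs of constant degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

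\begin{document}

\maketitle

\begin{abstract}
The sandwich theorem, conjectured by Kim and Vu and proved by Behague, Il'kovi\v{c} and Montgomery, transfers monotone properties from $G(n,p)$ to the random $d$-regular graph $G_d(n)$ when $d\gg\log n$. We prove a general embedding theorem for \emph{constant} $d$. If a random graph $S$ is invariant under relabelling, is $(\Delta/n)$-spread, and has maximum degree at most $\Delta$ and girth tending to infinity, then it can be coupled to lie inside $G_d(n)$ with high probability, for every fixed $d\geq 10^8\Delta^2$.

It follows that an $n$-vertex graph $H$ appears with high probability in a random regular graph of some constant degree if and only if it has bounded degree, girth tending to infinity and expectation threshold $O(1/n)$. Thus the logarithmic factor in the Kahn--Kalai theorem is not needed here. In particular, any given spanning tree with maximum degree $\Delta$ appears in $G_d(n)$ with $d=O(\Delta^2)$. The proof plants $S$ in a tuple of permutations and bounds a second moment using Fourier analysis on the symmetric group.
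\end{abstract}

\section{Introduction}\label{sec:intro}

One of the first questions to ask about a random graph is which subgraphs it is likely to contain. For the binomial random graph $G(n,p)$ there is now a very general answer. Say that a random graph $S$ with vertex set $[n]=\{1,\ldots,n\}$ is \emph{$q$-spread} if $\P(U\subset E(S))\leq q^{|U|}$ for every set $U$ of pairs. Frankston, Kahn, Narayanan and Park~\cite{FKNP} showed that $G(n,p)$ is then likely to contain some graph in the support of $S$ once $p\geq Kq\log n$, for an absolute constant $K$. This confirmed Talagrand's fractional version~\cite{Tal} of the Kahn--Kalai conjecture~\cite{KK}, which was later proved in full by Park and Pham~\cite{PP}. For sparse spanning structures such as Hamilton cycles and bounded degree trees we have $q=O(1/n)$, and the logarithm is needed to get rid of isolated vertices.

The random regular graph $G_d(n)$ is the uniformly random $d$-regular graph on $[n]$, where $dn$ is always taken to be even. It has no isolated vertices, and Robinson and Wormald~\cite{RW92,RW94} proved that it is Hamiltonian with high probability for each fixed $d\geq 3$. Their small subgraph conditioning method has since been applied to a number of other spanning structures, including $1$-factorisations~\cite{Jan,MRRW}, star factors~\cite{AsW} and regular factors~\cite{AH}; see also the survey~\cite{Wor}. Each application needs its own exact variance calculation. For a structure with no simple description, such as an arbitrary spanning tree, it is not clear how to begin one.

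When $d$ is larger, results can be imported from $G(n,p)$. Kim and Vu~\cite{KV} conjectured that, for $d=\omega(\log n)$, the graph $G_d(n)$ can be coupled between two binomial random graphs with edge probabilities $(1+o(1))d/n$. Following work including~\cite{DFRS,GIM,KV}, this sandwich conjecture was proved by Behague, Il'kovi\v{c} and Montgomery~\cite{BIM}. Its lower half, together with~\cite{FKNP}, finds every $O(1/n)$-spread structure in $G_d(n)$ once $d\geq C\log n$, for a large constant $C$. No argument through $G(n,p)$ can find spanning structures at constant degree, as they are not present in $G(n,p)$ at that density.

We show that a coupling nevertheless exists for constant $d$, if it is made directly with the structure we are looking for. Call a random graph on $[n]$ \emph{symmetric} if its distribution is invariant under permutations of $[n]$.

\begin{theorem}\label{thm:main}
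Let $\Delta\geq 1$ and $d\geq 10^8\Delta^2$ be fixed integers. For each $n$, let $S$ be a symmetric $(\Delta/n)$-spread random graph on $[n]$ with maximum degree at most $\Delta$. Suppose that, for each fixed $g$, with high probability $S$ has girth greater than $g$. Then there is a coupling of $S$ with $G\sim G_d(n)$ such that $\P(S\subset G)=1-o(1)$.
\end{theorem}

Taking $S$ to be a uniformly random copy of a given graph, we can determine exactly which graphs appear in random regular graphs of constant degree. The \emph{expectation threshold} $p_E(H)$ of a graph $H$ on $[n]$ is the least $p$ for which every subgraph of $H$ has at least one copy in $G(n,p)$ in expectation.

\begin{theorem}\label{thm:char}
For each $n$, let $H=H_n$ be a graph with vertex set $[n]$. The following are equivalent.
\begin{enumerate}[label=\emph{\roman*)}]
\item For some fixed even $d$, with high probability $G_d(n)$ contains a copy of $H$.
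\item For every sufficiently large fixed $d$, with high probability $G_d(n)$ contains a copy of $H$.
\item $\Delta(H)=O(1)$, the girth of $H$ tends to infinity, and $p_E(H)=O(1/n)$.
\end{enumerate}
\end{theorem}

This gives a way of deducing properties of $G_d(n)$ from the binomial random graph in a range where there is no sandwich. To find a bounded degree graph as a spanning subgraph of $G_d(n)$, it is enough to find it, with as much room to spare as we like, in a binomial random graph of constant average degree.

\begin{corollary}\label{cor:transfer}
Let $C\in\N$ be fixed and let $H=H_n$ be a graph on $[n]$ with $\Delta(H)=O(1)$. If $G(Cn,C/n)$ contains a copy of $H$ with high probability, then so does $G_d(n)$, for every sufficiently large fixed $d$.
\end{corollary}

Spanning trees are a natural first application. Trees of bounded degree and linear size are found in expanders of constant degree by the work of Friedman and Pippenger~\cite{FP}, and almost spanning ones by that of Alon, Krivelevich and Sudakov~\cite{AKS}. For spanning trees, Montgomery's theorem for $G(n,p)$~\cite{Mon} and the sandwich theorem cover $G_d(n)$ when $d\geq C\log n$, while the result of Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP} on pseudorandom graphs also needs $d$ to be at least a power of $\log n$. We do not know of an earlier proof of any part of the following for constant $d$.

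\begin{corollary}\label{cor:examples}
Let $\Delta\in\N$ and $\gamma>0$ be fixed, and let $H=H_n$ be a graph on $[n]$ with $\Delta(H)\leq\Delta$. With high probability, $G_d(n)$ contains a copy of $H$ in each of the following cases.
\begin{enumerate}[label=\emph{\alph*)}]
\item $H$ is a forest, and $d\geq 10^{10}\Delta^2$ is fixed.
\item $H$ is planar with girth at least $\gamma\log n$, and $d\geq d_0(\Delta,\gamma)$ is fixed.
\item $H$ is a subdivision of any graph in which each edge has become a path of length at least $\gamma\log n$, and $d\geq d_0(\Delta,\gamma)$ is fixed.
\end{enumerate}
\end{corollary}

Part b) includes every $2$-factor whose cycles have length at least $\gamma\log n$. Note that these statements concern one graph $H$ at a time. We do not prove that $G_d(n)$ contains all bounded degree spanning trees simultaneously.

Our proof is a second moment argument, but it never counts copies of $S$. We extend $S$ to a tuple of permutations and expand the density of this tuple in the Fourier basis of the symmetric group. By symmetry, all contributions from subgraphs with a vertex of degree~1 cancel exactly. So few subgraphs remain that the spread condition alone controls them. The result is a comparison theorem, Theorem~\ref{thm:tech}, which says that two symmetric spread distributions with the same small subgraph statistics become almost indistinguishable once enough random edges are added at each vertex.

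We have not optimised the constant in Theorem~\ref{thm:main}, but the dependence on $\Delta$ cannot be made linear. There are spanning trees with maximum degree $\Delta$ and a dominating set of size $O(n/\Delta)$, whereas with high probability every dominating set in $G_d(n)$ has size $\Omega(n\log d/d)$ (see~\cite{AlW}). We expect that this example is the worst one, so that the factor $\log n$ in~\cite{FKNP} should be replaced by $\log\Delta$.

\begin{conjecture}
There is some $K$ such that Theorem~\ref{thm:main} holds for each fixed $d\geq K\Delta\log(2\Delta)$.
\end{conjecture}

Section~\ref{sec:prelim} sets out our notation and explains the proof. Theorem~\ref{thm:main} is then proved in Sections~\ref{sec:coupling} to~\ref{sec:tech}, and its consequences are deduced in Section~\ref{sec:fixed}.

\section{Preliminaries and proof discussion}\label{sec:prelim}

\subsection{Notation}

Logarithms are natural, and `with high probability' means with probability $1-o(1)$ as $n\to\infty$. We write $\dtv$ for total variation distance. We let $(a)_k=a(a-1)\cdots(a-k+1)$, and often use that
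\begin{equation}\label{eq:falling}
(a)_k\geq (a/e)^k\qquad\text{for all integers }0\leq k\leq a.
\end{equation}
Forests have infinite girth. For graphs $J$ and $H$, $\emb(J,H)$ is the number of injective homomorphisms from $J$ to $H$, and $\aut(J)=\emb(J,J)$.

Let $\Sym_n$ be the group of permutations of $[n]$. Given $r\in\N$, an \emph{arc} is a triple $(x,y,i)\in[n]\times[n]\times[r]$, with \emph{tail} $x$, \emph{head} $y$ and \emph{colour} $i$. We identify $\sigma=(\sigma_1,\ldots,\sigma_r)\in\Sym_n^r$ with the set of arcs $\{(x,\sigma_i(x),i):x\in[n],i\in[r]\}$. Degrees, paths and cycles in a set of arcs are those of the multigraph obtained by forgetting colours and directions. A loop adds 2 to the degree and is a cycle of length 1, and two arcs joining the same two vertices form a cycle of length 2.

For a finite set $\Omega$, $L^2(\Omega)$ is the space of real functions on $\Omega$ with the inner product $\langle u,v\rangle=\E[uv]$, taken under the uniform distribution. Densities are also taken with respect to the uniform distribution.

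\subsection{Proof discussion}

\subsubsection{Planting}

We would like to plant $S$ in a random regular graph and show that the result cannot be told apart from an ordinary random regular graph. We do this in two stages. First, we extend $S$ to some $\sigma\in\Sym_n^r$ with $r=O(\Delta)$, while keeping the following two properties.

\begin{defn}
A distribution $\mu$ on $\Sym_n^r$ is \emph{symmetric} if it is invariant under relabelling the vertices. It is \emph{$(B,C)$-spread} if $\mu(J\subset\sigma)\leq B(C/n)^{|J|}$ for every set $J$ of arcs.
\end{defn}

Secondly, we hide each permutation $\sigma_i$ in a random digraph whose in-degrees and out-degrees all equal a large constant $m$.

\begin{defn}\label{def:ext}
Let $\cB$ be the set of permutations of $[n]\times[m]$. A \emph{random $m$-extension} of $\pi\in\Sym_n$ is formed by choosing functions $a,b:[n]\to[m]$ independently and uniformly at random, and then choosing $\beta\in\cB$ uniformly at random subject to
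\begin{equation}\label{eq:plant}
\beta(x,a(x))=(\pi(x),b(\pi(x)))\qquad\text{for each }x\in[n].
\end{equation}
Given a distribution $\mu$ on $\Sym_n^r$, let $\mu^+$ be the distribution of $\beta=(\beta_1,\ldots,\beta_r)\in\cB^r$, where $\sigma\sim\mu$ and, given $\sigma$, the $\beta_i$ are independent random $m$-extensions of the $\sigma_i$. Let $G(\beta)$ be the graph on $[n]$ in which distinct $x$ and $y$ are joined whenever some $\beta_i$ maps a point of $\{x\}\times[m]$ into $\{y\}\times[m]$, or vice versa.
\end{defn}

Our key result is the following.

\begin{theorem}\label{thm:tech}
Let $r,m,g\in\N$ and $B,C\geq 1$ satisfy $m\geq 2640rC^2$, and let $n$ be sufficiently large in terms of $m$. Let $\mu$ and $\nu$ be symmetric $(B,C)$-spread distributions on $\Sym_n^r$ such that $\mu(J\subset\sigma)=\nu(J\subset\sigma)$ for every set $J$ of at most $g$ arcs. Then,
\[
\dtv(\mu^+,\nu^+)\leq B\cdot 2^{(r-g)/2}.
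\]
\end{theorem}

The important point is that $m$ does not depend on $g$ or $B$. We will apply this with $\mu$ the distribution of our extension of $S$, and with $\nu$ almost uniform. To make $\mu$ and $\nu$ agree on small sets of arcs, we copy the short cycles of a uniformly random element of $\Sym_n^r$ into $\sigma$, and create no others. This takes the place of small subgraph conditioning~\cite{RW92}, and it is the only step which uses the girth of $S$.

\subsubsection{Fourier analysis to prove Theorem~\ref{thm:tech}}

In $G(n,p)$ with $p=O(1/n)$, the normalised second moment of the number of copies of a spanning graph is exponentially large. It is a sum over subgraphs, and there are about $\binom{n}{k}$ subgraphs with $k$ edges, up to a factor $e^{O(k)}$. For small $k$, almost all of them are forests.

The space $L^2(\Sym_n^r)$ splits into \emph{levels}, where level $k$ holds the information which can be seen in $k$ arcs but not in fewer (as used, for example, by Ellis, Friedgut and Pilpel~\cite{EFP}). A function of $k$ arcs which ignores one of their $2k$ ends contributes nothing at level $k$. By symmetry, the probability of seeing a given set of arcs depends only on which of these ends coincide. Inclusion--exclusion then lets us discard every set of arcs in which some end is alone at its vertex. This leaves at most $(enk)^k$ of the $n^{2k}$ choices for the ends, which is just the saving needed to bound the squared norm of level $k$ by $B^2\cdot O(rC^2)^k$, with no dependence on $n$. The disappearance of vertices of degree 1 is familiar from the study of words in uniformly random permutations (see Nica~\cite{Nic} and, for higher representations, Cassidy~\cite{Cas}). Here we use it for an arbitrary symmetric distribution.

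It remains to show that taking random $m$-extensions multiplies the squared norm of level $k$ by at most $2^r\cdot O(1/m)^k$. This comes from an exact formula, which refines the second moment calculation of Bollob\'as and McKay~\cite{BM} for perfect matchings.

\subsubsection{Paper outline}

In Section~\ref{sec:coupling}, we construct $\sigma$ and deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:tech}. We bound the levels of a symmetric spread distribution in Section~\ref{sec:levels}, and study random extensions in Section~\ref{sec:ext}. These are combined in Section~\ref{sec:tech} to prove Theorem~\ref{thm:tech}. Theorem~\ref{thm:char} and the two corollaries are proved in Section~\ref{sec:fixed}.

\subsection{Contiguity results}\label{sec:contig}

We use the following standard facts for fixed degrees (see~\cite{Wor}). The regular configuration multigraph, and its bipartite version, is simple with probability bounded away from 0, and is uniformly distributed when conditioned to be simple. For fixed $g$, the probability that $G_d(n)$ has girth greater than $g$ is bounded away from 0. So is the probability that independent copies of $G_{d-1}(n)$ and $G_1(n)$ are edge-disjoint.

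Two sequences of distributions are \emph{contiguous} if the same events hold with high probability in both. This relation is preserved by taking products of a fixed number of independent factors. Part a) below is due to Molloy, Robalewska, Robinson and Wormald~\cite{MRRW} and part b) to Greenhill, Janson, Kim and Wormald~\cite{GJKW}. For part c), see~\cite{Jan,MRRW,Wor}.

\begin{theorem}\label{thm:contig}
\begin{enumerate}[label=\emph{\alph*)}]
\item For fixed $t\geq 3$, a uniformly random $t$-regular spanning subgraph of $K_{n,n}$ is contiguous to the union of $t$ independent uniformly random perfect matchings of $K_{n,n}$, conditioned to be edge-disjoint.
\item For fixed $t\geq 2$, the multigraph of a uniformly random element of $\Sym_n^t$ is contiguous to the $2t$-regular configuration multigraph.
\item For fixed odd $d\geq 5$, $G_d(n)$ is contiguous to the union of independent copies of $G_{d-1}(n)$ and $G_1(n)$, conditioned to be edge-disjoint.
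\end{enumerate}
\end{theorem}

We need this only for the next lemma. Let $\upsilon$ be the uniform distribution on $\Sym_n^r$.

\begin{lemma}\label{lem:transfer}
Let $r\geq 1$, $m\geq 4$ and $d>2rm$ be fixed, and let $\cQ=\cQ_n$ be an increasing family of graphs on $[n]$. If $G(\beta)\in\cQ$ with high probability when $\beta\sim\upsilon^+$, then $G_d(n)\in\cQ$ with high probability.
\end{lemma}

\begin{proof}
In a random $m$-extension, the pairs not prescribed by \eqref{eq:plant} form an $(m-1)$-regular bipartite configuration multigraph between two copies of $[n]$, which is independent of $\pi$. Thus $G(\beta)$ is the simple graph underlying the union of $r$ uniformly random permutations and $r$ such multigraphs, all independent.

The conclusion that this graph lies in $\cQ$ with high probability survives each of the following changes. First, condition the $r$ bipartite multigraphs to be simple. Next, using Theorem~\ref{thm:contig}~a), replace each of them by $m-1$ uniformly random permutations conditioned to be disjoint as matchings. Finally, add independent uniformly random permutations until there are $t=\lfloor d/2\rfloor$ in total.

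The events on which we have now conditioned all hold whenever the multigraph of the $t$ permutations is simple. Therefore, for a uniformly random element of $\Sym_n^t$, the probability that its multigraph is simple and not in $\cQ$ is $o(1)$. By Theorem~\ref{thm:contig}~b), the same holds for the configuration multigraph, so $G_{2t}(n)\in\cQ$ with high probability. If $d$ is odd, then we finish by applying Theorem~\ref{thm:contig}~c).
\end{proof}

\section{The coupling}\label{sec:coupling}

In this section we prove Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:tech}.

\subsection{Extension process}

Let $\Delta$, $d$ and $S$ be as in Theorem~\ref{thm:main}. Set $r=8\Delta$ and $m=4\cdot 10^6\Delta$, so that $m\geq 2640r\cdot 12^2$ and $d>2rm$. Fix $\eps\in(0,1)$ and $g\in\N$, and let $n$ be large. We call a cycle \emph{short} if it has length at most $g$.

Let $\cU=\cU_n$ be a family of graphs on $[n]$, closed under isomorphism, with $\P(S\in\cU)\geq\eps$. Let $F$ be distributed as $S$ conditioned on lying in $\cU$ and having no short cycle. Then $F$ is symmetric and, for each set $U$ of pairs,
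\begin{equation}\label{eq:Fspread}
\P(U\subset E(F))\leq \frac{2}{\eps}\Big(\frac{\Delta}{n}\Big)^{|U|}.
\end{equation}

\noindent\textbf{Copy the short cycles.} Choose $\tau\in\Sym_n^r$ uniformly at random, independently of $F$. Let $Z$ be the set of arcs of $\tau$ which lie in a short cycle, and let $R$ be the set of their ends. For a set $J$ of arcs, let $J/R$ be the multigraph of $J\setminus Z$ with all the vertices in $R$ identified to a single vertex. Similarly, let $F/R$ be $F$ with the vertices in $R$ identified. The process fails unless the following hold.
\begin{enumerate}[label=\textbf{A\arabic*}]
\item The short cycles of $\tau$ are vertex-disjoint, $|R|\leq\log n$, and $\tau/R$ has no short cycle.\label{A1}
\item $F/R$ has no short cycle.\label{A2}
\end{enumerate}

\noindent\textbf{Colour $F$.} Direct each edge of $F$ from its smaller end to its larger end, and take the edges in lexicographic order. Give the edge from $x$ to $y$ a colour chosen uniformly at random from those in $[r]$ which do not appear on an arc with tail $x$ or with head $y$, either in $Z$ or among the edges already coloured. At most $2(\Delta-1)+4\leq 4\Delta$ colours are excluded, so there are always at least $4\Delta$ choices. Let $\vec F$ be the resulting set of arcs. The process fails unless the following holds.
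\begin{enumerate}[label=\textbf{A\arabic*},start=3]
\item Each colour appears at most $n/4$ times in $\vec F$.\label{A3}
\end{enumerate}

\noindent\textbf{Complete the permutations.} A \emph{completion} is some $\sigma\in\Sym_n^r$ containing $Z\cup\vec F$, and its other arcs are called \emph{new}. A completion is \emph{valid} if $\sigma/R$ has no short cycle. Choose a valid completion $\sigma$ uniformly at random.

\medskip

\noindent\textbf{Relabel.} Condition on the process not failing, and apply a uniformly random relabelling of $[n]$. Let $\mu$ and $\nu$ be the resulting distributions of $\sigma$ and $\tau$, respectively. Both are symmetric.

\subsection{Analysis overview and deduction of Theorem~\ref{thm:main}}

The process has the following properties.

\begin{claim}\label{clm:main}
\begin{enumerate}[label=\alph*)]
\item With high probability, \ref{A1}--\ref{A3} hold.
\item Whenever \ref{A1}--\ref{A3} hold, there is a valid completion.
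\item $\mu$ and $\nu$ are $(4/\eps,12)$-spread.
\item $\mu(J\subset\sigma)=\nu(J\subset\sigma)$ for every set $J$ of at most $g$ arcs.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Claim~\ref{clm:main} and Theorem~\ref{thm:tech}]
Let $\cQ(\cU)$ be the family of graphs on $[n]$ which contain a member of $\cU$. If $\beta\sim\mu^+$, then $G(\beta)$ contains a relabelled copy of $F$, and so lies in $\cQ(\cU)$. By Claim~\ref{clm:main}~a), we have $\dtv(\nu^+,\upsilon^+)\leq\dtv(\nu,\upsilon)=o(1)$. Theorem~\ref{thm:tech} therefore gives
\[
\upsilon^+\big(G(\beta)\notin\cQ(\cU)\big)\leq\frac{4}{\eps}\cdot 2^{(r-g)/2}+o(1).
\]
The left-hand side does not depend on $g$, so it is $o(1)$. By Lemma~\ref{lem:transfer}, we have shown the following.
\begin{enumerate}[label=\textbf{B}]
\item If $\cU=\cU_n$ is closed under isomorphism and $\P(S\in\cU)$ is bounded away from 0, then $G_d(n)\in\cQ(\cU)$ with high probability.\label{B}
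\end{enumerate}

Now let
\[
\delta_n=\max_{\cU}\big(\P(S\in\cU)-\P(G_d(n)\in\cQ(\cU))\big),
\]
where the maximum is over all families closed under isomorphism. Suppose that $\delta_n\geq\eps$ for infinitely many $n$. Take $\cU_n$ to be a maximiser for these $n$, and the family of all graphs otherwise. This contradicts \ref{B}, and so $\delta_n=o(1)$.

By the max-flow min-cut theorem (that is, Strassen's theorem for finite sets), the isomorphism classes of $S$ and $G_d(n)$ can be coupled so that the first embeds in the second with probability at least $1-\delta_n$. Choose representatives $S_0$ and $G_0$ of these classes on $[n]$, with $S_0\subset G_0$ whenever this is possible, and apply the same uniformly random relabelling to both. As $S$ and $G_d(n)$ are symmetric, this is the required coupling.
\end{proof}

\subsection{The process is unlikely to fail: proof of Claim~\ref{clm:main} a)}

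By \eqref{eq:falling}, for every set $J$ of arcs,
\begin{equation}\label{eq:tauspread}
\P(J\subset\tau)\leq (e/n)^{|J|}.
\end{equation}
Hence $\tau$ has $O(1)$ short cycles in expectation, and $|R|\leq\log n$ with high probability. Any short cycle in $\tau/R$ comes from a path in $\tau\setminus Z$ of length at most $g$ with both ends in $R$. If there is such a path, or if two short cycles of $\tau$ meet, then $\tau$ contains a set of $k\leq 3g$ arcs spanning fewer than $k$ vertices. By \eqref{eq:tauspread}, this has probability $O(1/n)$. Thus \ref{A1} holds with high probability.

As $F$ has no short cycle, \ref{A2} fails only if two vertices of $R$ are within distance $g$ in $F$. As $F$ is symmetric, has bounded degree and is independent of $\tau$, this has probability $O(\log^2n/n)$ given any $\tau$ satisfying \ref{A1}.

Finally, $F$ has at most $\Delta n/2$ edges, and each receives a given colour with conditional probability at most $1/(4\Delta)$. The number of uses of that colour is thus dominated by a binomial random variable with mean at most $n/8$, and \ref{A3} holds with high probability by Chernoff's bound.

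\subsection{Valid completions exist: proof of Claim~\ref{clm:main} b)}

Fix an outcome of $\tau$ and $\vec F$ satisfying \ref{A1}--\ref{A3}. Each colour class of $Z\cup\vec F$ is a partial injection, so completions exist. In every completion there are the same number $n_i\geq n/2$ of new arcs with colour $i$.

Let $L=\lfloor\log^2n\rfloor$. For any completion $\sigma$, one vertex of $\sigma/R$ has degree at most $2r\log n$ and the others have degree at most $2r$. Thus at most $L$ elements of $[n]$ are within distance $g$ of any given vertex in $\sigma/R$, and the same is true in $F/R$. Say that two arcs of $\sigma$ are \emph{far apart} if no end of one is within distance $g$ in $\sigma/R$ of an end of the other. Each arc is then far apart from all but at most $4L$ arcs of each colour.

We use the switching method of McKay~\cite{McK}. To \emph{switch} two new arcs $\alpha=(x,y,i)$ and $\alpha'=(x',y',i)$ is to replace them by $(x,y',i)$ and $(x',y,i)$. This gives another completion.

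\begin{claim}\label{clm:switch}
Suppose that $\alpha$ and $\alpha'$ are far apart, and that $\alpha'$ lies in no short cycle of $\sigma/R$. Let $\sigma'$ be obtained by switching them. Then neither of the two added arcs lies in a short cycle of $\sigma'/R$.
\end{claim}

\begin{proof}
A short cycle using exactly one added arc would contain a path in $\sigma/R$ of length less than $g$ from $\{x,y\}$ to $\{x',y'\}$, and there is no such path. If a short cycle uses both, then deleting them leaves two paths in $\sigma/R$ (possibly of length 0) which avoid $\alpha'$. Neither goes from $\{x,y\}$ to $\{x',y'\}$, so one of them joins $x'$ to $y'$. With $\alpha'$ it forms a short cycle of $\sigma/R$, a contradiction.
\end{proof}

Now choose $\sigma$ uniformly from all completions. Any $j\leq g$ given arcs are all new arcs of $\sigma$ with probability at most $(3/n)^j$. By \ref{A2}, each short cycle of $\sigma/R$ has $j\geq 1$ new arcs. As we walk round it, each new arc is entered within distance $g$ in $F/R$ of the vertex where the previous new arc was left. There are therefore at most $(2rnL)^j$ possibilities for this sequence of new arcs. The expected number of new arcs lying in short cycles of $\sigma/R$ is thus at most $\sum_{j\leq g}j(6rL)^j\leq\sqrt n$.

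Take a completion for which this number is as small as possible, and hence at most $\sqrt n$. Suppose some new arc $\alpha$, of colour $i$, lies in a short cycle. As $n_i>4L+\sqrt n$, there is a new arc $\alpha'$ of colour $i$ which is far apart from $\alpha$ and lies in no short cycle. By Claim~\ref{clm:switch}, switching $\alpha$ and $\alpha'$ reduces the number of new arcs in short cycles, a contradiction. The completion is therefore valid.

\subsection{Spread: proof of Claim~\ref{clm:main} c)}

Keep $\tau$ and $\vec F$ fixed, and let $\sigma$ be a uniformly random valid completion. We first show that, for every set $J$ of arcs,
\begin{equation}\label{eq:newspread}
\P(\text{every arc of $J$ is a new arc of $\sigma$})\leq (9/n)^{|J|}.
\end{equation}

Let $J'$ be a set of arcs disjoint from $Z\cup\vec F$, with $j$ arcs of colour $i$, and let $\alpha=(x,y,i)$ be an arc not in $J'\cup Z\cup\vec F$. In a valid completion containing $J'$ and $\alpha$, there are at least $n_i-4L-j$ new arcs $\alpha'\notin J'$ of colour $i$ which are far apart from $\alpha$. By Claim~\ref{clm:switch}, switching $\alpha$ with any of them gives a valid completion $\sigma'$ containing $J'$. We can recover $\alpha'$, and so the original completion, from $\sigma'$, because $y'=\sigma'_i(x)$ and $x'=(\sigma_i')^{-1}(y)$. Hence,
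\[
(n_i-4L-j)\cdot\P(J'\cup\{\alpha\}\subset\sigma)\leq\P(J'\subset\sigma).
\]

Let $n'=n_i-4L\geq n/3$, and suppose that $J$ has $k$ arcs of colour $i$, where we may assume that $k\leq n_i$. Adding these arcs one at a time, we see that if $k\leq n'$ then they contribute a factor of at most $1/(n')_k\leq(3e/n)^k$ to the probability in \eqref{eq:newspread}. If $k>n'$, then using only the first $n'$ of them gives a factor of at most
\[
(3e/n)^{n'}\leq(3e/n)^kn^{4L}\leq(9/n)^k,
\]
as $k\geq n/3$ and $3e<9$. Multiplying over the colours gives \eqref{eq:newspread}.

Now consider the whole process before relabelling. If it does not fail and $J\subset\sigma$, then $J$ has a partition $J_0\cup J_1\cup J_2$ such that $J_0\subset\tau$, $J_1\subset\vec F$ and the arcs in $J_2$ are new. Using \eqref{eq:tauspread}, \eqref{eq:Fspread}, the $4\Delta$ choices for each colour, and \eqref{eq:newspread}, the probability of this is at most
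\[
\sum_{J_0,J_1,J_2}\Big(\frac en\Big)^{|J_0|}\cdot\frac2\eps\Big(\frac{\Delta}{n}\cdot\frac{1}{4\Delta}\Big)^{|J_1|}\cdot\Big(\frac9n\Big)^{|J_2|}\leq\frac2\eps\Big(\frac{12}{n}\Big)^{|J|}.
\]
Conditioning on the process not failing at most doubles this bound, and relabelling preserves it. The bound for $\nu$ follows in the same way from \eqref{eq:tauspread}.

\subsection{Small sets of arcs: proof of Claim~\ref{clm:main} d)}

Fix $\tau$ satisfying \ref{A1} and a valid completion $\sigma$. Call a finite vertex set together with a set of at most $g$ coloured arcs on it a \emph{pattern}. For a pattern $J$ and $\rho\in\Sym_n^r$, let $N(J,\rho)$ be the number of injections $V(J)\to[n]$ taking every arc of $J$ to an arc of $\rho$ of the same colour. We show by induction on $v=|V(J)|$ that
\begin{equation}\label{eq:samecounts}
N(J,\sigma)=N(J,\tau).
\end{equation}
This is trivial if $v=0$. If $J$ has an isolated vertex $u$, then $N(J,\rho)=(n-v+1)N(J-u,\rho)$, and \eqref{eq:samecounts} follows by induction.

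Suppose that $J$ has a vertex $u$ of degree 1. As $\rho$ consists of permutations, each injection counted by $N(J-u,\rho)$ has exactly one extension to $u$ which respects the arc at $u$. This extension is either injective, or sends $u$ to the image of exactly one other vertex $w$. Writing $J_w$ for the pattern obtained by identifying $u$ with $w$, we get
\[
N(J,\rho)=N(J-u,\rho)-\sum_{w\in V(J)\setminus\{u\}}N(J_w,\rho),
\]
and \eqref{eq:samecounts} again follows by induction.

Suppose, then, that $J$ has minimum degree at least 2, and let $J'$ be a copy of $J$ in $\rho\in\{\sigma,\tau\}$. If $J'\not\subset Z$, then $J'/R$ has at least one edge and at most one vertex of degree 1, so it contains a cycle. This is a short cycle in $\rho/R$, which is impossible. Thus all copies of $J$ in $\sigma$ or $\tau$ lie in their common subset $Z$, and \eqref{eq:samecounts} holds.

Finally, let $J$ be a set of at most $g$ arcs, spanning $v$ vertices. A uniformly random relabelling of $\rho$ contains $J$ with probability $N(J,\rho)/(n)_v$. Hence \eqref{eq:samecounts} implies Claim~\ref{clm:main}~d).

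\section{Main cancellation argument}\label{sec:levels}

\subsection{Levels}

For $A\subset[n]$, let $E_A$ be the orthogonal projection in $L^2(\Sym_n)$ onto the functions which depend only on the restriction of a permutation to $A$. For $0\leq j\leq n$, let $T_j$ be the average of $E_A$ over all sets $A$ of size $j$.

We use some basic representation theory, which can be found in~\cite{Sag}. The space $L^2(\Sym_n)$ is the orthogonal sum of its isotypic components $V_\lambda$, indexed by the partitions $\lambda=(\lambda_1,\lambda_2,\ldots)$ of $n$. For $0\leq k\leq n-1$, let $W_k$ be the sum of the $V_\lambda$ with $\lambda_1=n-k$.

\begin{lemma}\label{lem:eigen}
Let $\lambda$ be a partition of $n$, and let $k=n-\lambda_1$. Each $T_j$ acts on $V_\lambda$ as a scalar $t_j(\lambda)$, and
\[
0\leq t_j(\lambda)\leq\Big(\frac{2e}{n}\Big)^k(j)_k\qquad\text{and}\qquad t_k(\lambda)\geq\binom nk^{-1}.
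\]
Moreover, $E_A$ vanishes on $W_k$ whenever $|A|<k$.
\end{lemma}

\begin{proof}
We have $(T_ju)(\pi)=\E\,u(\pi\xi)$, where $\xi$ is a uniformly random permutation among those fixing a uniformly random $j$-set pointwise. The distribution of $\xi$ is invariant under conjugation. By Schur's lemma, $T_j$ acts on $V_\lambda$ as the scalar $\E\chi_\lambda(\xi)/f^\lambda$, where $\chi_\lambda$ is the irreducible character and $f^\lambda$ is the number of standard Young tableaux of shape $\lambda$. The numerator is the dimension of the space of vectors fixed by $\Sym_{n-j}$ in this representation. By the branching rule, $t_j(\lambda)$ is therefore the proportion of standard Young tableaux of shape $\lambda$ whose first row contains $1,\ldots,n-j$.

In particular, $t_j(\lambda)=0$ if $j<k$. In that case, for $u\in W_k$, the average of $\|E_Au\|^2$ over the $j$-sets $A$ is $\langle T_ju,u\rangle=0$, which gives the last statement.

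Let $\bar\lambda=(\lambda_2,\lambda_3,\ldots)$. A tableau is determined by its rows below the first, so $f^\lambda\leq\binom nkf^{\bar\lambda}$. Exactly $f^{\bar\lambda}$ tableaux have first row $1,\ldots,n-k$, so $t_k(\lambda)\geq\binom nk^{-1}$.

Suppose that $k\leq j\leq n/2$. At most $\binom jkf^{\bar\lambda}$ tableaux have $1,\ldots,n-j$ in their first row. As $\lambda_2\leq k$, any standard filling of $\bar\lambda$ with $k$ numbers from $\{k+1,\ldots,n\}$ extends to a standard tableau of shape $\lambda$, so $f^\lambda\geq\binom{n-k}{k}f^{\bar\lambda}$. Hence $t_j(\lambda)\leq(j)_k/(n-k)_k\leq(2j/n)^k$. The bound $t_j(\lambda)\leq(2j/n)^k$ is trivial when $j>n/2$. By \eqref{eq:falling}, $j^k\leq e^k(j)_k$ for $j\geq k$, which completes the proof.
\end{proof}

For $\bk=(k_1,\ldots,k_r)\in\{0,\ldots,n-1\}^r$, let $|\bk|=\sum_ik_i$, $W_\bk=\bigotimes_iW_{k_i}$ and $T_\bk=\bigotimes_iT_{k_i}$. The space $L^2(\Sym_n^r)$ is the orthogonal sum of the $W_\bk$, and we write $h_\bk$ for the projection of a function $h$ onto $W_\bk$.

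\subsection{Bounding the levels of a symmetric function}

For $h\in L^2(\Sym_n^r)$ and a set $J$ of arcs, let $\hat h(J)=\E[h(\sigma)\mathbf 1_{\{J\subset\sigma\}}]$, with $\sigma$ uniform. If $h$ is the density of $\mu$, then $\hat h(J)=\mu(J\subset\sigma)$.

\begin{lemma}\label{lem:levels}
Let $k\geq 1$ and $B,C\geq 0$. Let $h\in L^2(\Sym_n^r)$ be invariant under relabelling the vertices, and suppose that $|\hat h(J)|\leq B(C/n)^k$ for every set $J$ of $k$ arcs. Then,
\[
\sum_{|\bk|=k}\|h_\bk\|^2\leq B^2(120rC^2)^k.
\]
\end{lemma}

\begin{proof}
Fix $\bk$ with $|\bk|=k$. We read a vector $z\in[n]^{2k}$ as a list of the tails and heads of $k$ arcs, of which the first $k_1$ have colour 1, the next $k_2$ have colour 2, and so on. Let $X$ be the set of $z$ such that, within each colour, the tails are distinct and the heads are distinct. For $z\in X$, we write $\hat h(z)$ for the value of $\hat h$ on the corresponding set of $k$ arcs.

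There are $\prod_i(n)_{k_i}$ choices for the tails. For each of them, the choices for the heads partition $\Sym_n^r$ into events of probability $1/\prod_i(n)_{k_i}$. The operator $T_\bk$ is the average of the conditional expectations with respect to these partitions, so, for all $u,v\in L^2(\Sym_n^r)$,
\begin{equation}\label{eq:form}
\langle T_\bk u,v\rangle=\sum_{z\in X}\hat u(z)\hat v(z).
\end{equation}
By Lemma~\ref{lem:eigen}, $T_\bk$ preserves $W_\bk$, and its eigenvalues there are at least $\prod_i\binom n{k_i}^{-1}$. Let $u\in W_\bk$ satisfy $T_\bk u=h_\bk$. Then \eqref{eq:form} gives
\begin{equation}\label{eq:two}
\|h_\bk\|^2=\sum_{z\in X}\hat u(z)\hat h(z)\qquad\text{and}\qquad\sum_{z\in X}\hat u(z)^2=\langle h_\bk,u\rangle\leq\|h_\bk\|^2\prod_{i=1}^r\binom n{k_i}.
\end{equation}

\begin{claim}\label{clm:zero}
If $\phi:X\to\mathbb R$ does not depend on one of the $2k$ coordinates, then $\sum_{z\in X}\hat u(z)\phi(z)=0$.
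\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:zero}]
Suppose that this coordinate is an end of an arc of colour $i$, and fix all the other coordinates. If $\sigma$ contains the other $k-1$ arcs, then, as $\sigma_i$ is a permutation, there is exactly one value of the free coordinate for which $\sigma$ contains the remaining arc, and this value gives a vector in $X$. Therefore, summing $\hat u(z)$ over the free coordinate gives $\hat u(J)$, where $J$ is the set of the other $k-1$ arcs.

As a function of $\sigma_i$, the indicator $\mathbf 1_{\{J\subset\sigma\}}$ depends only on the restriction of $\sigma_i$ to a set of size $k_i-1$. By Lemma~\ref{lem:eigen} it is orthogonal to $W_\bk$, and so $\hat u(J)=0$.
\end{proof}

We can now replace $\hat h$ by a function with small support.

\begin{claim}\label{clm:psi}
There is some $\psi:X\to\mathbb R$ with at most $(enk)^k$ non-zero values, such that $|\psi|\leq4^kB(C/n)^k$ and $\sum_z\hat u(z)\psi(z)=\sum_z\hat u(z)\hat h(z)$.
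\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:psi}]
If $2k>n$, then $|X|\leq n^{2k}\leq(enk)^k$, and we take $\psi=\hat h$. Suppose that $2k\leq n$. For $z\in X$ and $I\subset[2k]$, form $z^I\in X$ by replacing the coordinates in $I$ with distinct values which do not appear among the coordinates outside $I$. As $h$ is invariant under relabelling, the value of $\hat h$ at a vector depends only on which of its coordinates are equal. Thus $\hat h(z^I)$ is well defined, and does not depend on the coordinates of $z$ in $I$. Let
\[
\psi(z)=\sum_{I\subset[2k]}(-1)^{|I|}\hat h(z^I).
\]
The bound on $|\psi|$ is immediate. By Claim~\ref{clm:zero}, only the term with $I=\emptyset$ contributes to $\sum_z\hat u(z)\psi(z)$, which gives the required identity.

Suppose that the value of some coordinate $s$ of $z$ appears nowhere else in $z$. For each $I\not\ni s$, the same pairs of coordinates are equal in $z^I$ as in $z^{I\cup\{s\}}$. The corresponding terms cancel, and $\psi(z)=0$. Hence, if $\psi(z)\neq0$, then every value in $z$ appears at least twice, and so $z$ has at most $k$ distinct values. There are at most $\binom nkk^{2k}\leq(enk)^k$ such vectors.
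\end{proof}

By \eqref{eq:two}, Claim~\ref{clm:psi} and the Cauchy--Schwarz inequality,
\[
\|h_\bk\|^2\leq\prod_{i=1}^r\binom n{k_i}\cdot\sum_{z\in X}\psi(z)^2\leq\prod_{i=1}^r\binom n{k_i}\cdot(enk)^k\cdot16^kB^2\Big(\frac Cn\Big)^{2k}.
\]
Finally, $\sum_{|\bk|=k}\prod_i\binom n{k_i}\leq\binom{rn}k\leq(ern/k)^k$. The powers of $n$ and of $k$ cancel, and we are left with $B^2(16e^2rC^2)^k\leq B^2(120rC^2)^k$.
\end{proof}

\section{The second moment of a random extension}\label{sec:ext}

For $\pi\in\Sym_n$, let $p_\pi\in L^2(\cB)$ be the density of a random $m$-extension of $\pi$. Define $P:L^2(\Sym_n)\to L^2(\cB)$ by $Pu=\E[u(\pi)p_\pi]$, with $\pi$ uniform, and let $K=P^*P$.

\begin{lemma}\label{lem:ext}
Let $m\geq3$, and let $n$ be sufficiently large in terms of $m$. For each $0\leq k\leq n-1$, the operator $K$ preserves $W_k$, and its eigenvalues there lie between $0$ and $2(11/m)^k$.
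\end{lemma}

\begin{proof}
We first show that $K$ is a positive combination of the operators $T_j$. For $\pi,\pi'\in\Sym_n$, let $c_j(\pi,\pi')$ be the number of $j$-sets on which they agree. With $\pi,\pi'$ independent and uniform, we have
\begin{equation}\label{eq:kernels}
\langle Ku,v\rangle=\E\big[u(\pi)v(\pi')\langle p_\pi,p_{\pi'}\rangle\big]\qquad\text{and}\qquad\langle T_ju,v\rangle=\E\big[u(\pi)v(\pi')\cdot j!\,c_j(\pi,\pi')\big].
\end{equation}
For the second identity, note that $(E_Au)(\pi')=(n)_j\,\E[u(\pi)\mathbf 1_{\{\pi|_A=\pi'|_A\}}]$ if $|A|=j$, and that $(n)_j/\binom nj=j!$.

By Definition~\ref{def:ext}, $p_\pi(\beta)$ is $(mn)!/(mn-n)!$ times the probability, over $a$ and $b$, that \eqref{eq:plant} holds. Take independent choices $(a,b)$ for $\pi$ and $(a',b')$ for $\pi'$, and let $A=\{x:a(x)=a'(x)\}$. Some $\beta\in\cB$ satisfies both sets of constraints exactly when
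\[
\pi|_A=\pi'|_A\qquad\text{and}\qquad\{y:b(y)=b'(y)\}=\pi(A).
\]
A given $j$-set on which $\pi$ and $\pi'$ agree arises in this way with probability $\big(m^{-j}(1-1/m)^{n-j}\big)^2$. There are then $2n-j$ different constraints, and a uniformly random $\beta$ satisfies them with probability $(mn-2n+j)!/(mn)!$. Therefore $\langle p_\pi,p_{\pi'}\rangle=\sum_{j=0}^nw_j\cdot j!\,c_j(\pi,\pi')$, where
\[
w_j=\frac{(mn)!\,(mn-2n+j)!}{(mn-n)!^2\,j!}\cdot\frac{(m-1)^{2(n-j)}}{m^{2n}}.
\]
By \eqref{eq:kernels}, $K=\sum_{j=0}^nw_jT_j$.

Let $M=(m-2)n$ and $\theta=(m-1)^{-2}$, so that $w_j=w_0\binom{M+j}j\theta^j$ and $1-\theta=m(m-2)/(m-1)^2$. By Stirling's formula,
\[
w_0=(1+o(1))\frac{\sqrt{m(m-2)}}{m-1}\left(\frac{m^{m-2}(m-2)^{m-2}}{(m-1)^{2m-4}}\right)^n=(1+o(1))(1-\theta)^{M+1/2}.
\]
As $\theta\leq1/4$, we have $w_0\leq2(1-\theta)^{M+1}$ for large $n$. Differentiating $\sum_{j\geq0}\binom{M+j}j\theta^j=(1-\theta)^{-M-1}$ exactly $k$ times with respect to $\theta$, we get
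\[
\sum_{j=0}^nw_j(j)_k\leq w_0\frac{(M+k)_k\,\theta^k}{(1-\theta)^{M+1+k}}\leq2\left(\frac{(m-1)n}{m(m-2)}\right)^k\leq2\Big(\frac{2n}m\Big)^k,
\]
where we have used that $M+k\leq(m-1)n$ and $\theta/(1-\theta)=1/(m(m-2))$. By Lemma~\ref{lem:eigen}, $K$ acts on each $V_\lambda\subset W_k$ as the non-negative scalar
\[
\sum_{j=0}^nw_jt_j(\lambda)\leq\Big(\frac{2e}n\Big)^k\cdot2\Big(\frac{2n}m\Big)^k\leq2\Big(\frac{11}m\Big)^k.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:tech}}\label{sec:tech}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Let $h$ be the density of $\mu$ minus the density of $\nu$. Then $h$ is invariant under relabelling and $\E h=0$. For each set $J$ of arcs, $\hat h(J)$ is the difference of two numbers in $[0,B(C/n)^{|J|}]$, and it is zero if $|J|\leq g$. Lemma~\ref{lem:levels}, applied with $0$ in place of $B$ when $1\leq k\leq g$, shows that $h_\bk=0$ whenever $|\bk|\leq g$. For $k>g$, it gives $\sum_{|\bk|=k}\|h_\bk\|^2\leq B^2(120rC^2)^k$.

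The density of $\mu^+$ minus the density of $\nu^+$ is $P^{\otimes r}h$. By Lemma~\ref{lem:ext}, the operator $K^{\otimes r}$ preserves each $W_\bk$, with eigenvalues at most $2^r(11/m)^{|\bk|}$. As $m\geq2640rC^2$, we obtain
\[
\|P^{\otimes r}h\|^2=\sum_\bk\langle K^{\otimes r}h_\bk,h_\bk\rangle\leq2^rB^2\sum_{k>g}\Big(\frac{1320rC^2}m\Big)^k\leq2^{r-g}B^2.
\]
Hence $\dtv(\mu^+,\nu^+)=\frac12\E|P^{\otimes r}h|\leq B\cdot2^{(r-g)/2}$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Embedding a given graph}\label{sec:fixed}

\subsection{Spread of a random copy}

The following routine calculation lets us apply Theorem~\ref{thm:main} to a given graph.

\begin{lemma}\label{lem:copy}
Let $D\in\N$ be fixed, and let $H=H_n$ be a graph on $[n]$ with $\Delta(H)\leq D$ and girth tending to infinity. Suppose that
\begin{equation}\label{eq:emb}
\emb(J,H)\leq n^v(D/n)^k
\end{equation}
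for every connected subgraph $J$ of $H$ with $v$ vertices and $k\geq1$ edges. Then, for each fixed $d\geq10^{10}D^2$, with high probability $G_d(n)$ contains a copy of $H$.
\end{lemma}

\begin{proof}
Let $S$ be a uniformly random relabelling of $H$, and let $U$ be a graph with $k$ edges and $v\leq 2k$ vertices, all in $[n]$ and none of them isolated. Multiplying \eqref{eq:emb} over the components of $U$, and using \eqref{eq:falling}, we get
\[
\P(U\subset S)=\frac{\emb(U,H)}{(n)_v}\leq e^v\Big(\frac Dn\Big)^k\leq\Big(\frac{8D}n\Big)^k.
\]
Thus Theorem~\ref{thm:main} applies with $\Delta=8D$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:char}}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Clearly ii) implies i). Suppose that i) holds. Then $\Delta(H)\leq d$ for large $n$. For each fixed $g$, the graph $G_d(n)$ has girth greater than $g$ with probability bounded away from 0, so the girth of $H$ tends to infinity. The configuration multigraph contains $k\leq dn/2$ given edges with probability at most
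\[
\frac{d^{2k}}{(dn-1)(dn-3)\cdots(dn-2k+1)}\leq\frac{d^{2k}}{(dn/2)_k}\leq\Big(\frac{2ed}n\Big)^k.
\]
It is simple with probability bounded away from 0, so $G_d(n)$ is $(C/n)$-spread for some $C=C(d)$. For large $n$, each subgraph of $H$ has at least $1/2$ copies in $G_d(n)$ in expectation, and hence at least one in $G(n,2C/n)$. Thus iii) holds.

Suppose now that iii) holds, with $\Delta(H)\leq\Delta$ and $p_E(H)\leq p=C/n$ for some fixed $\Delta,C\in\N$. Let $J$ be a connected subgraph of $H$ with $v$ vertices and $k\geq1$ edges. Take a maximal collection of vertex-disjoint copies of $J$ in $H$, and let $c\geq1$ be its size. Their union has at least one copy in $G(n,p)$ in expectation, so
\[
1\leq\frac1{c!}\left(\frac{n^vp^k}{\aut(J)}\right)^c,\qquad\text{and hence}\qquad c\cdot\aut(J)\leq en^vp^k.
\]
Every copy of $J$ in $H$ contains one of the $cv$ vertices of this union, and is traced out by a walk of length $2k$ from that vertex. Therefore,
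\[
\emb(J,H)\leq\aut(J)\cdot cv\Delta^{2k}\leq ev\Delta^{2k}n^vp^k\leq n^v(6\Delta^2C/n)^k,
\]
as $ev\leq e(k+1)\leq6^k$. Lemma~\ref{lem:copy}, with $D=6\Delta^2C$, now gives ii).
\end{proof}

\subsection{Proofs of Corollaries~\ref{cor:transfer} and~\ref{cor:examples}}

\begin{proof}[Proof of Corollary~\ref{cor:transfer}]
For each fixed $g$, the expected number of cycles of length at most $g$ in $G(Cn,C/n)$ is bounded. By Harris's inequality, there are none with probability bounded away from 0. Thus the girth of $H$ tends to infinity.

Let $J$ be a subgraph of $H$ with $k\geq1$ edges and $v\leq2k$ vertices, none of them isolated. For large $n$, it has at least $1/2$ copies in $G(Cn,C/n)$ in expectation. As $(Cn)_v\leq(eC)^{2k}(n)_v$ by \eqref{eq:falling}, it has at least one copy in expectation in $G(n,2e^2C^3/n)$. Adding isolated vertices to $J$ does not reduce this expectation. Hence $p_E(H)=O(1/n)$, and Theorem~\ref{thm:char} applies.
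\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
In each case the girth of $H$ tends to infinity. Let $J$ be a connected subgraph of $H$ with $v$ vertices and $k\geq1$ edges. Embedding a spanning tree of $J$ one vertex at a time gives
\[
\emb(J,H)\leq n\Delta^{v-1}\leq n^v(\Delta/n)^k\cdot n^{k-v+1}.
\]
In case a), $k-v+1=0$, so we can apply Lemma~\ref{lem:copy} with $D=\Delta$.

In the other two cases we claim that $k-v+1\leq2k/(\gamma\log n)$. In case b), if $J$ is not a tree, then every face in a plane drawing of $J$ has length at least $\gamma\log n$, and the bound follows from Euler's formula. In case c), at most $k/(\gamma\log n)$ of the subdividing paths lie entirely in $J$, and deleting one edge from each of them leaves a forest. Thus $n^{k-v+1}\leq e^{2k/\gamma}$ in both cases, and we can apply Lemma~\ref{lem:copy} with $D=\lceil e^{2/\gamma}\Delta\rceil$.
\end{proof}

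\end{document}
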